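\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\1}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\title{The law of the iterated logarithm for sums of random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

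\begin{document}

\begin{abstract}
We determine the almost sure size of the partial sums of a Steinhaus or Rademacher random multiplicative function $f$, including the leading constant. Almost surely,
$$
\lim_{X\to\infty}\ \max_{X\le x\le X^2}\frac{|\sum_{k\le x}f(k)|}{\sqrt x(\log\log x)^{1/4}}=\sqrt{\kappa V_\infty},
$$
where $V_\infty\in(0,\infty)$ is a critical chaos mass built from the Euler product of $f$, and $\kappa$ is $1$ in the Steinhaus model and $12/\pi^2$ in the Rademacher model. This removes the last unbounded factor from the known upper bounds and proves the law of the iterated logarithm conjectured by Verreault, together with its Rademacher analogue.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A \emph{Steinhaus} random multiplicative function is a completely multiplicative function $f$ whose values at the primes are independent and uniform on the unit circle. A \emph{Rademacher} random multiplicative function is multiplicative, supported on the squarefree integers, and takes independent uniform values in $\{\pm1\}$ at the primes. A question going back to Wintner \cite{Wintner} asks for a law of the iterated logarithm for
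\[
 M_f(x)=\sum_{k\le x}f(k).
\]
We answer it in both models.

The answer involves the Euler product of $f$ on the critical line. With $P(k)$ the largest prime factor of $k$ and $P(1)=1$, put
\[
 F_y(t)=\sum_{P(k)\le y}\frac{f(k)}{k^{1/2+it}},\qquad
 C_f(y)=\E|F_y(t)|^2,\qquad
 Z_y=\frac1{2\pi C_f(y)}\int_{\mathbb R}\frac{|F_y(t)|^2}{1/4+t^2}\,dt.
\]
Thus $C_f(y)$ is $\prod_{p\le y}(1-1/p)^{-1}$ in the Steinhaus model and $\prod_{p\le y}(1+1/p)$ in the Rademacher model.

\subsection{Main result}
Write $\log_2x=\log\log x$ and $\log_3x=\log\log_2x$, and set
\[
 (\kappa,\K)=\begin{cases}(1,\mathbb C),&f\text{ Steinhaus},\\ (12/\pi^2,\mathbb R),&f\text{ Rademacher}.\end{cases}
\]

\begin{theorem}\label{thm:main}
In either model, $\sqrt{\log_2y}\,Z_y$ converges in probability as $y\to\infty$ to a random variable $V_\infty$ that is almost surely finite and positive. There is an absolute constant $c>0$ such that, almost surely as $X\to\infty$,
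\[
 \max_{X\le x\le X^2}\frac{|M_f(x)|}{\sqrt x(\log_2x)^{1/4}}
 =\sqrt{\kappa V_\infty}+O\big((\log_2X)^{-c}\big).
\]
\end{theorem}

The proof allows $c=10^{-5}$, a value we have not tried to optimize. It also shows that every smaller value is approached in every such window.

\begin{theorem}\label{thm:cluster}
In either model, almost surely as $X\to\infty$,
\[
 \Big\{\frac{M_f(x)}{\sqrt x(\log_2x)^{1/4}}:X\le x\le X^2\Big\}
 \longrightarrow\big\{z\in\K:|z|\le\sqrt{\kappa V_\infty}\big\}
\]
in the Hausdorff distance.
\end{theorem}

In the Steinhaus model, the first assertion of Theorem~\ref{thm:main} is due to Gorodetsky and Wong \cite{GW}; see \cite[Section~1]{Verreault} for the present normalization. They also proved that $(\log_2x)^{1/4}M_f(x)/\sqrt x$ converges in law to $\sqrt{V_\infty}$ times an independent standard complex Gaussian. Related results appear in \cite{Hardy,HKK}. We construct $V_\infty$ directly in both models, because we need an almost sure approximation to it.

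\subsection{History of the problem}
Wintner's bound $M_f(x)\ll x^{1/2+\varepsilon}$ was sharpened by Hal\'asz \cite{Halasz}, and then to $\sqrt x(\log_2x)^{2+\varepsilon}$ by Basquin \cite{Basquin} and Lau--Tenenbaum--Wu \cite{LTW}. Harper \cite{HarperLow} discovered the role of critical multiplicative chaos in the low moments of $M_f(x)$. He then proved \cite{HarperLarge} that in both models, for each function $V(x)\to\infty$, almost surely
\begin{equation}\label{eq:harper-lower}
 |M_f(x)|\ge\frac{\sqrt x(\log_2x)^{1/4}}{V(x)}\qquad\text{for arbitrarily large }x,
\end{equation}
and he conjectured that the exponent $1/4$ is sharp. Mastrostefano \cite{Mastrostefano} confirmed this for the sum over integers with a prime factor above $\sqrt x$, and Caich \cite{Caich} reached the exponent $3/4+\varepsilon$ for the full sum. The exponent $1/4+\varepsilon$ was obtained independently by Durkan and Pearce-Crump \cite{DPC} and by Verreault \cite{Verreault}; Atherfold \cite{Atherfold} has since treated two related models. The best previous upper bound is Verreault's estimate
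\begin{equation}\label{eq:previous}
 M_f(x)\ll\sqrt x(\log_2x)^{1/4}G(\log_3x),
\end{equation}
valid almost surely when $G$ is eventually nondecreasing and $\sum_\ell\ell\log\ell/G(\ell)^2<\infty$. For instance, $G(t)=t^{1+\varepsilon}$ is admissible. He conjectured \cite[Conjecture~1.4]{Verreault} that in the Steinhaus model
\begin{equation}\label{eq:limsup}
 \limsup_{x\to\infty}\frac{|M_f(x)|}{\sqrt x(\log_2x)^{1/4}}
\end{equation}
equals $\sqrt{V_\infty}$ almost surely.

More recently, Buraczewski and Iksanov \cite{BI1,BI2} proved self-normalized laws of the iterated logarithm in the Rademacher model. Their normalization is $\sqrt{2Q(x)\log_2x}$, where $Q(x)$ is a random quadratic variation, and they identify the corresponding cluster set as $[-1,1]$. They also showed that \eqref{eq:limsup} is either almost surely infinite or else finite, positive and nonconstant, and left open which alternative holds.

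\subsection{Corollaries of the main result}
The following two statements are immediate from Theorem~\ref{thm:main}.

\begin{corollary}
In either model, the upper limit \eqref{eq:limsup} equals $\sqrt{\kappa V_\infty}$ almost surely. In particular, Verreault's conjecture holds, and almost surely
\[
 M_f(x)\ll_f\sqrt x(\log_2x)^{1/4}.
\]
\end{corollary}

Thus \eqref{eq:previous} holds for every $G$ tending to infinity, and it is the finite alternative of Buraczewski and Iksanov that occurs. For the simple random walk, the law of the iterated logarithm describes exceptional times. Here the extreme size is attained in every large window $[X,X^2]$, and in particular the running maximum satisfies an asymptotic formula.

\begin{corollary}
In either model, almost surely as $X\to\infty$,
\[
 \max_{1\le x\le X}\frac{|M_f(x)|}{\sqrt x}\sim\sqrt{\kappa V_\infty}\,(\log_2X)^{1/4}.
\]
\end{corollary}

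\subsection{Proof strategy and comparison with earlier work}
The proofs in \cite{Caich,DPC,Verreault} bound $M_f(x)$ through the quadratic variation of a martingale indexed by the primes, and bound that variation by a total mass such as $Z_y$. One should not expect this to give the true order. For the branching random walk, A\"{\i}d\'ekon and Shi \cite{AS} showed that the analogue of $\sqrt{\log_2y}\,Z_y$ converges in probability while its upper limit is almost surely infinite.

Our main observation is that any such excess mass lies on a few very short intervals of the frequency variable $t$, which we call peaks. The contribution of a peak to $M_f(x)/\sqrt x$ has a modulus that varies extremely slowly with $x$. It therefore has far fewer than $\log x$ chances to be large, and it does not receive the amplification by $\sqrt{\log_2x}$ that the rest of the sum does.

Accordingly, we condition on the primes up to $y$, where $\log x/\log y$ is a small power of $\log_2x$, and split the Perron integral into three parts. The first is supported essentially where all the partial Euler products stay well below their maximal size. In Section~\ref{sec:chaos} we show that its mass is asymptotic to $V_\infty/\sqrt{\log_2y}$ at \emph{all} large scales, and that its Fourier transform is uniformly small at large arguments. The second part consists of the peaks, and the third has negligible mass. Section~\ref{sec:removal} discards these two parts. The first part is a polynomial of small degree in the remaining $f(p)$, and Section~\ref{sec:gaussian} compares its maximum with that of a Gaussian process. This gives the upper and lower bounds together.

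Several ingredients come from earlier work. Tilted measures and barriers for random Euler products, and the reading of covariances as Fourier transforms of the chaos, are taken from Harper \cite{HarperLow,HarperLarge}. Imposing the barrier only after an intermediate time follows the treatment of the Seneta--Heyde norming by Boutaud and Maillard \cite{BM}. Fourier decay for critical Gaussian chaos was proved in \cite{CCFG}. We obtain both the concentration and the decay from an Efron--Stein inequality combined with a sieve bound, which avoids two-point estimates. The error terms are handled with the test points of \cite{LTW}, the prime martingale of \cite{Caich}, and a frequency-localized version of the stopped energy estimate in \cite[Lemma~4.1]{Verreault}. The Gaussian comparison adapts the interpolation method of \cite{Chatterjee,CCK}, which Koike \cite{Koike} developed for homogeneous sums.

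\section{Preliminaries}

\subsection{Notation}
The letter $p$ denotes a prime. We let $\F_y$ be generated by the $f(p)$ with $p\le y$, and a subscript $p^-$ refers to the primes strictly below $p$. We write $\omega(k)$ for the number of prime factors of $k$, and $\R_y$ for the set of squarefree $k>1$ all of whose prime factors exceed $y$. The Fourier transform is $\widehat\phi(t)=\int\phi(v)e^{-itv}\,dv$. The norm $\|\cdot\|_2$ is that of $L^2(\mathbb R)$ or $\ell^2$, while $\|\cdot\|_{L^q}$ is used for random variables. We put $v^+=\max(v,0)$. Implied constants and the positive constants $c,C$ are absolute unless a dependence is indicated, and may change from line to line.

\subsection{Probabilistic tools}
The first part of the next lemma is a form of the stopped Hoeffding inequality used in \cite{Caich}. The second is Garsia's energy inequality.

\begin{lemma}\label{lem:martingale}
\leavevmode
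\begin{enumerate}
\item Let $a_p$ be complex and $\F_{p^-}$-measurable, for $p$ in a finite set of primes exceeding $y$. For $\lambda,v>0$,
\[
 \Prob\Big(\Big|\sum_pf(p)a_p\Big|>\lambda\sqrt v,\ \sum_p|a_p|^2\le v\Bigm|\F_y\Big)\le4e^{-\lambda^2/4}.
\]
\item Let $0=A_{-1}\le A_0\le\dots\le A_k$ be adapted to a filtration $(\mathcal H_j)$, and suppose that $\E[A_k-A_{j-1}\mid\mathcal H_j]\le a$ for $0\le j\le k$. Then $\E\exp(A_k/(2a))\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For complex $\theta$, Hoeffding's lemma shows that $\exp(\Re(\theta\sum f(p)a_p)-\frac12|\theta|^2\sum|a_p|^2)$ has conditional mean at most $1$. Apply Markov's inequality with $\theta=\pm\lambda/\sqrt{2v}$ and $\pm i\lambda/\sqrt{2v}$ to get (i). For (ii), note that
\[
 A_k^r\le r!\sum_{j_1\le\dots\le j_r}\prod_{l=1}^r(A_{j_l}-A_{j_l-1}).
\]
Summing over $j_r$, conditioning on $\mathcal H_{j_{r-1}}$, and repeating gives $\E A_k^r\le r!\,a^r$.
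\end{proof}

\begin{lemma}\label{lem:moments}
Let $q\ge2$.
\begin{enumerate}
\item Let $X$ be a bounded complex function of finitely many $f(p)$. Let $\nabla_pX$ be the supremum of the absolute change in $X$ when the single value $f(p)$ is altered. Then
\[
 \|X-\E X\|_{L^q}\ll\sqrt q\,\Big\|\Big(\sum_p(\nabla_pX)^2\Big)^{1/2}\Big\|_{L^q}.
\]
\item If $\lambda(a,b)$ is finitely supported on pairs with $ab$ squarefree and $\omega(ab)\le d$, then
\[
 \Big\|\sum_{a,b}\lambda(a,b)f(a)\overline{f(b)}\Big\|_{L^q}\le(2q)^{d/2}\|\lambda\|_2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the Efron--Stein moment inequality \cite[Theorem~2]{BBLM}, applied to the real and imaginary parts of $\pm X$. For (ii), multiply the $f(p)$ by independent uniform signs, which preserves their joint law. Given $f$, the sum is a polynomial of degree at most $d$ in these signs, and its $L^2$ norm is at most $2^{d/2}\|\lambda\|_2$ by Cauchy--Schwarz. By Bonami's inequality \cite{Bonami}, its $L^q$ norm is at most $(q-1)^{d/2}$ times larger.
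\end{proof}

We also need standard facts about the maximum $G^*$ of $M$ centred, jointly Gaussian variables $G_\alpha$; see \cite{BLM}. If all variances are at most $\sigma_+^2$, then
\begin{equation}\label{eq:gauss-upper}
 \E G^*\le\sigma_+\sqrt{2\log M},\qquad \Prob(|G^*-\E G^*|>\lambda\sigma_+)\le2e^{-\lambda^2/2}.
\end{equation}
If $\E(G_\alpha-G_\beta)^2\ge2\sigma_-^2$ for all $\alpha\ne\beta$, then the Sudakov--Fernique comparison with independent variables gives
\begin{equation}\label{eq:gauss-lower}
 \E G^*\ge\sigma_-\big(\sqrt{2\log M}-O(1)\big).
\end{equation}

\subsection{Number theoretic tools}
We use Mertens' estimates, the prime number theorem with its classical error term, and the bound
\begin{equation}\label{eq:smooth}
 \#\{k\le x:P(k)\le y\}\ll x\exp\Big(-\frac{\log x}{2\log y}\Big)\qquad(x\ge y\ge2),
\end{equation}
all of which are in \cite{Tenenbaum}. The sieve results in the next proof are in \cite[Chapter~6]{FI}.

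\begin{lemma}\label{lem:sieve}
Let $y$ be large.
\begin{enumerate}
\item If $\phi$ is locally absolutely continuous on an interval $I$ of length at least $1$, then
\[
 \sum_{k\in\R_y,\ \log k\in I}\frac{|\phi(\log k)|^2}k\ll\frac1{\log y}\int_I\big(|\phi|^2+y^{-1}|\phi'|^2\big).
\]
\item If $10\le K\le\log y$ and $\phi\in C^1(\mathbb R)$ has compact support in $[\frac K2\log y,\infty)$, then
\[
 \sum_{k\in\R_y}\frac{\phi(\log k)}k=\prod_{p\le y}\Big(1-\frac1p\Big)\int\phi+O\Big(\frac1{\log y}\int\big(K^{-1}|\phi|+y^{-1/2}|\phi'|\big)\Big).
\]
\item If $\widehat\phi$ is bounded and supported in $[-\sqrt y,\sqrt y]$, then for every real $s$ the matrix with entries $(ab)^{-1/2}\phi(s-\log ab)$, $a,b\in\R_y$, has operator norm $\ll\sup|\widehat\phi|/\log y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $I$ into cells of length $\delta\asymp y^{-1/2}$. A cell containing some $\log k$ with $k>y$ corresponds to an interval of $\gg\sqrt y$ integers. By the upper bound sieve, the sum of $1/k$ over the $k\in\R_y$ in that interval is $O(\delta/\log y)$. On each cell $\sup|\phi|^2\ll\delta^{-1}\int|\phi|^2+\delta\int|\phi'|^2$, and (i) follows.

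In (ii), a cell starting at $v\ge\frac K2\log y$ corresponds to $H\asymp\delta e^v$ integers. By the fundamental lemma, $(1+O(1/K))H\prod_{p\le y}(1-1/p)$ of them have no prime factor up to $y$, and only $O(H/y+e^{v/2})$ of these fail to be squarefree. The sum of $1/k$ is therefore $(1+O(1/K))\delta\prod_{p\le y}(1-1/p)$. On the cell, $\phi$ differs from its average by at most $\int|\phi'|$, which gives (ii).

By (i) and Plancherel, the map $g\mapsto(k^{-1/2}\widehat g(\log k))_k$ from $L^2[-\sqrt y,\sqrt y]$ to $\ell^2(\R_y)$ has norm $O((\log y)^{-1/2})$. The matrix in (iii) is the product of this map, multiplication by $\widehat\phi(t)e^{its}/(2\pi)$, and the transpose of this map.
\end{proof}

\subsection{Reduction to test points}

\begin{lemma}\label{lem:interpolation}
There is $c_0\in(0,1)$ such that almost surely, for all large $s$ and all $|s'-s|\le s^{-1/c_0}$,
\[
 |M_f(e^s)-M_f(e^{s'})|\le e^{s/2}.
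\]
\end{lemma}

\begin{proof}
By \cite[Lemma~2.3]{LTW}, and \cite[Lemma~2.4]{Verreault} for the Steinhaus model, there is $c_0\in(0,1)$ such that for $x_j=\lfloor\exp(j^{c_0})\rfloor$ the oscillation of $M_f$ on $[x_{j-1},x_j]$ is almost surely $O_f(\sqrt{x_j}/\log x_j)$. Since $\log(x_j/x_{j-1})\asymp(\log x_j)^{1-1/c_0}$, the points $e^s$ and $e^{s'}$ lie in the same or adjacent intervals.
\end{proof}

\subsection{Critical chaos and the tilted measure}
Put
\[
 \varrho_u(t)=\frac{|F_u(t)|^2}{C_f(u)},\qquad d\nu=\frac{dt}{2\pi(1/4+t^2)}.
\]
Then $\nu$ is a probability measure, $Z_u=\int\varrho_u\,d\nu$, and $C_f(u)\asymp\log u$. Harper's low moment estimates \cite{HarperLow} give, in both models,
\begin{equation}\label{eq:low-moment}
 \E Z_u^{2/3}\ll(\log_2u)^{-1/3}
\end{equation}
for large $u$; this form is \cite[Lemma~2.6]{Verreault}.

The Euler product gives $\varrho_u(t)=\prod_{p\le u}(1+\theta_p(t))$, where the factors are positive, independent, and of mean one, and
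\begin{equation}\label{eq:local}
 \theta_p(t)=2p^{-1/2}\Re(f(p)p^{-it})+O(1/p).
\end{equation}
Let $\Q_t$ be the measure under which the $f(p)$ are independent with densities $1+\theta_p(t)$ relative to their original laws. We also write $\Q_t[\cdot]$ for its expectation. If $A$ is bounded and $\F_u$-measurable and $u'\le u$, then
\begin{equation}\label{eq:tilt}
 \E[\varrho_u(t)A\mid\F_{u'}]=\varrho_{u'}(t)\,\Q_t[A\mid\F_{u'}].
\end{equation}
For integers $j\ge1$, set
\[
 y_j=\exp(e^j),\qquad\G_j=\F_{y_j},\qquad\rho_j=\varrho_{y_j},\qquad W_j(t)=j-\log\rho_j(t).
\]
Thus $\rho_j=e^{j-W_j}$, and large values of the Euler product correspond to low values of $W_j$.

\section{The truncated chaos mass}\label{sec:chaos}

From now on $N$ is a large power of $2$, and $n$ denotes an integer in the macroblock $[N,2N]$ unless stated otherwise. The parameters are
\begin{gather*}
 K=N^{1/10000},\qquad h=N^{1/1000},\qquad J=\lfloor N^{1/100}\rfloor,\qquad m=J^4,\\
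 b_0=\tfrac54\log N,\qquad\Delta=\tfrac1{100}\log N,\qquad Y_n=y_n^{7K}.
\end{gather*}
A statement holds \emph{typically} if it fails with probability $O(N^{-c})$. By Borel--Cantelli, such a statement almost surely holds for all large $N$.

Fix a smooth even function $\eta$ with values in $[0,1]$, supported on $1/N\le|t|\le N$, equal to $1$ on $2/N\le|t|\le N/2$, and with $\eta^{(r)}\ll_rN^r$. Put $d\nu_N=\eta^2\,d\nu$ and
\[
 D_N=\frac1{\sqrt\pi}\int\rho_JW_J^+\,d\nu_N.
\]
This variant of the derivative martingale will be our approximation to $V_\infty$.

\subsection{The tilted walk}

\begin{lemma}\label{lem:walk}
\leavevmode
\begin{enumerate}
\item For all real $t$ and all integers $j,r,q\ge1$,
\[
 \Q_t[W_j(t)^2]\ll j^2,\qquad\Q_t\big[|\partial_t^r\log F_{y_j}(t)|^q\big]\ll_{r,q}e^{jrq}.
\]
In particular, $\Q_t[|W_j^{(r)}(t)|^q]\ll_{r,q}e^{jrq}$.
\item Let $1/N\le|t|\le N$, $J\le j<j+k\le3N$, and $v\in\mathbb R$. Let $H(v)$ be the $\Q_t$-probability that $v+W_l(t)-W_j(t)\ge0$ for all $j<l\le j+k$. Then
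\[
 H(v)\ll\frac{v^++\log N}{\sqrt k},\qquad H(v)=\frac{v^+}{\sqrt{\pi k}}+O\Big(\frac{\log N}{\sqrt k}+\frac{v^2}k\Big).
\]
Moreover, $\Q_t(W_{j+k}(t)-W_j(t)\in[v,v+1])\ll k^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Taylor expansion, $\log(1+\theta_p)$ has mean $\frac12\E\theta_p^2+O(p^{-3/2})$ and variance $\E\theta_p^2+O(p^{-3/2})$ under $\Q_t$. By \eqref{eq:local},
\begin{equation}\label{eq:theta-variance}
 \E\theta_p^2=\frac2p\big(1+\iota\cos(2t\log p)\big)+O(p^{-3/2}),
\end{equation}
where $\iota=0$ in the Steinhaus model and $\iota=1$ in the Rademacher model. This gives the first bound in (i). The contribution of $p$ to $\partial_t^r\log F_{y_j}$ is $(-i\log p)^r(f(p)p^{-1/2-it}+O_r(1/p))$. It has size $O_r(p^{-1/2}\log^rp)$ and $\Q_t$-mean $O_r(p^{-1}\log^rp)$, so the second bound follows from Hoeffding's inequality and Mertens' estimates.

In the setting of (ii), the prime number theorem gives, for $l>J$,
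\[
 \sum_{y_{l-1}<p\le y_l}\frac{1+\iota\cos(2t\log p)}p=\int_{e^{l-1}}^{e^l}\frac{1+\iota\cos(2tv)}v\,dv+O(Ne^{-J})=1+O(Ne^{-J}).
\]
Hence the independent increments $W_l-W_{l-1}$ have mean $O(Ne^{-J})$ and variance $2+O(Ne^{-J})$. Each is a sum of independent terms whose centred absolute third moments total $O(y_J^{-1/2})$. By the Berry--Esseen inequality in the Wasserstein metric \cite[Chapter~3]{CGS}, each can be coupled to a centred Gaussian of variance $2$ with $L^1$ error $O(Ne^{-J})$.

We can therefore find a Brownian motion $B$ with $\E B_1^2=2$ such that, outside an event of probability $O(N^{-10})$, we have $|W_l-W_j-B_{l-j}|\le1$ for $j\le l\le j+k$, and $B$ oscillates by at most $\log N$ on each unit subinterval of $[0,k]$. By the reflection principle,
\[
 \Prob\big(\min_{[0,k]}B\ge-v\big)=\Prob(|B_k|\le v^+).
\]
This function of $v$ is $(\pi k)^{-1/2}$-Lipschitz, is at most $v^+/\sqrt{\pi k}$, and equals $v^+/\sqrt{\pi k}+O(v^2/k)$. The estimates for $H$ follow on shifting $v$ by $O(\log N)$. The last claim holds because $B_k$ has density $O(k^{-1/2})$.
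\end{proof}

Let $\mathcal A\in\G_J$ be the event that
\[
 Z_{y_J}\le J^{-1/3},\qquad\int\rho_JW_J^2\,d\nu\le J^3,
\]
and that $\rho_JW_J^+\,d\nu_N/dt$ has total variation at most $e^{2J}$. On $\mathcal A$, Cauchy--Schwarz gives $D_N\le J^{4/3}$. Let $\mathcal B$ be the event that $W_j(t)\ge-3\log N$ whenever $|t|\le N$ and $J\le j\le3N$.

\begin{lemma}\label{lem:apriori}
Typically $\mathcal A$ and $\mathcal B$ occur, and
\begin{align}
 \int\varrho_u\,(1-\eta^2+N^{-8})\,d\nu&\le N^{-3/4}&&(u\ge1),\label{eq:outside}\\
 \int_{-N}^N\varrho_u\,\frac{dt}{1+|t|}&\le J^2N^{-1/2}&&(u\ge y_{N/2}),\label{eq:weighted}\\
 \int_{-N}^N\rho_je^{-j}|W_j'|\,\frac{dt}{1+|t|}&\le2J^3N^{-1/2}&&(N/2\le j\le2N).\label{eq:weighted-derivative}
\end{align}
\end{lemma}

\begin{proof}
We use \eqref{eq:tilt} and Lemma~\ref{lem:walk} throughout. The first condition in $\mathcal A$ fails with probability $O(J^{-1/9})$ by \eqref{eq:low-moment}. The quantities in the other two conditions have means $O(J^2)$ and $O(NJe^J)$. Next,
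\[
 \E\sup_{|t|\le N}\rho_j(t)\le1+\int_{-N}^N\Q_t[|W_j'(t)|]\,dt\ll Ne^j,
\]
so $\Prob(\mathcal B^c)\ll1/N$ by Markov's inequality and a union bound over $j$.

The left side of \eqref{eq:outside} is a nonnegative martingale in $u$ with mean $O(1/N)$, so Doob's maximal inequality applies. On $\mathcal B$, we may insert into \eqref{eq:weighted} the indicator that $W_j(t)\ge-3\log N$ for $J<j\le N/2$. For $u\ge y_{N/2}$ this gives a nonnegative martingale with mean $O(JN^{-1/2}\log N)$, and Doob's inequality applies again. Finally,
\[
 e^{-j}|W_j'|\le J+J^{-300}(e^{-j}|W_j'|)^{301}.
\]
The contribution of the last term to \eqref{eq:weighted-derivative}, summed over $j$, has mean $O(N^{-2}\log N)$.
\end{proof}

\subsection{Concentration above a barrier}
The next lemma measures the effect of revealing one layer of primes on an integral of a function of $W_j$.

\begin{lemma}\label{lem:layer}
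Let $J<j\le3N$ and condition on $\G_{j-1}$. Let $B(t,v)$ be a complex $\G_{j-1}$-measurable function that vanishes for $|t|>N$ and is continuous together with its first two derivatives in $v$. Put
\[
 X=\int B(t,W_j(t))\,dt,\qquad\beta(t)=\sup_{|v-W_j(t)|\le1/N}\big(|\partial_vB(t,v)|+|\partial_v^2B(t,v)|\big).
\]
Then, under the conditional law and for $q\ge2$,
\[
 \|X-\E X\|_{L^q}\ll\sqrt q\,\Big\|\Big(e^{-j}\int\beta^2\,dt\Big)^{1/2}\Big\|_{L^q}.
\]
\end{lemma}

\begin{proof}
Let $y_{j-1}<p\le y_j$. Replacing $f(p)$ by another value $f'(p)$ changes $W_j(t)$ by
\[
 2p^{-1/2}\Re\big((f(p)-f'(p))p^{-it}\big)+O(1/p),
\]
which is less than $1/N$ in size. With $g(t)=\partial_vB(t,W_j(t))$, Taylor's formula and Cauchy--Schwarz give
\[
 (\nabla_pX)^2\ll\frac{|\widehat g(\log p)|^2+|\widehat g(-\log p)|^2}p+\frac N{p^2}\int\beta^2.
\]
The function $g$ does not depend on $p$ and is supported in $[-N,N]$. Lemma~\ref{lem:sieve}(i) and Plancherel therefore give $\sum_p(\nabla_pX)^2\ll e^{-j}\int\beta^2$. Now apply Lemma~\ref{lem:moments}(i).
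\end{proof}

We impose a barrier at height $b$ by means of the smooth weights
\[
 \chi(v)=\frac1{1+e^{-1000v}},\qquad\Pi_k^b(t)=\prod_{J<j\le k}\chi(W_j(t)-b).
\]
They decrease in $k$ and in $b$. For $J<k\le2N$ and $W_*=\min_{J<j\le k}W_j$, we have
\begin{equation}\label{eq:sandwich}
 \1_{\{W_*\ge b+\Delta\}}-N^{-8}\le\Pi_k^b\le(\Pi_k^b)^{1/2}\le\1_{\{W_*\ge b-\Delta\}}+N^{-5}.
\end{equation}
Also $e^{-v}\chi(v)\le e^{-|v|}$ for all real $v$. Define
\[
 g_n=\eta\,(\Pi_n^h)^{1/2},\qquad\mu_n(\xi)=\int e^{i\xi t}\rho_n\,g_n^2\,d\nu=\int e^{i\xi t}\rho_n\Pi_n^h\,d\nu_N.
\]

\begin{proposition}\label{prop:mass}
Typically, the following hold simultaneously for all $N\le n\le2N$.
\begin{enumerate}
\item For $b\in\{b_0,h\}$ and $y_n\le u\le Y_n$,
\[
 \sqrt n\int\varrho_u\Pi_n^b\,d\nu_N=D_N+O(J^{-1/5}).
\]
\item For every integer $\xi$ with $e^{3J}\le|\xi|\le e^{3N}$, we have $\sqrt n\,\mu_n(\xi)\ll J^{-1/5}$.
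\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The conditional mean.} For $|b|\le h$ and $t$ in the support of $\eta$, \eqref{eq:sandwich} and Lemma~\ref{lem:walk}(ii) give
\[
 \sqrt n\,\Q_t[\Pi_n^b\mid\G_J]=\pi^{-1/2}W_J^++O\big(h+W_J^2N^{-1/2}\big).
\]
Hence, on $\mathcal A$,
\begin{equation}\label{eq:mean}
 \int\rho_J\,\big|\sqrt n\,\Q_t[\Pi_n^b\mid\G_J]-\pi^{-1/2}W_J^+\big|\,d\nu_N\ll hJ^{-1/3}\ll J^{-7/30}.
\end{equation}

\emph{The martingale increments.} In this step we allow any $J<n\le2N$. Put $n'=n+\lceil\log(7K)\rceil$, so that $y_{n'}\ge Y_n$, and consider
\[
 X_j=\E\Big[\int e^{i\xi t}\rho_{n'}\Pi_n^b\,d\nu_N\Bigm|\G_j\Big]=\int e^{i\xi t}\rho_j\,\Q_t[\Pi_n^b\mid\G_j]\,d\nu_N\qquad(J\le j\le n').
\]
For $J<j\le n$ let
\[
 R_j(v)=\Pi_{j-1}^b\prod_{l=j}^n\chi(v+W_l-W_j-b),
\]
and for $j>n$ let $R_j(v)=\Pi_n^b$. The differences $W_l-W_j$ are independent of $\G_j$ under $\Q_t$. Thus $X_j$ has the form required in Lemma~\ref{lem:layer}, with
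\[
 B(t,v)=e^{i\xi t}e^{j-v}\,\Q_t[R_j(v)\mid\G_{j-1}]\,\frac{d\nu_N}{dt}.
\]
The first two derivatives of $\log\chi$ are $O(\min\{1,\log(1/\chi)\})$. It follows that $R_j$, $R_j'$ and $R_j''$ are $O(\min\{R_j^{1/2},N^2R_j\})$, and that $R_j(v)\asymp R_j(W_j)=\Pi_n^b$ when $|v-W_j|\le1/N$. Consequently,
\begin{equation}\label{eq:beta}
 \beta(t)\ll\rho_j\min\Big\{\Q_t[(\Pi_n^b)^{1/2}\mid\G_j],\ N^2\,\Q_t[\Pi_n^b\mid\G_j]\Big\}\frac{d\nu_N}{dt}.
\end{equation}

\emph{Proof of (i).} Take $\xi=0$ and $q=2$, and write $\Pi_k=\Pi_k^{b_0}$. Since $\Pi_n^b\le\Pi_n$, the first bound in \eqref{eq:beta} gives
\[
 \E|X_j-X_{j-1}|^2\ll\int\Q_t\Big[e^{-W_j}\,\Q_t[\Pi_n^{1/2}\mid\G_j]^2\Big]\,d\nu_N.
\]
Suppose that $j\le n$. By \eqref{eq:sandwich} and Lemma~\ref{lem:walk}(ii),
\[
 e^{-W_j}\Q_t[\Pi_n^{1/2}\mid\G_j]^2\ll e^{-W_j}\Pi_j\frac{(|W_j-b_0|+\log N)^2}{n-j+1}\ll\frac{N^{-5/4}\log^2N}{n-j+1}\,\Pi_{j-1}e^{-|W_j-b_0|/2}.
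\]
We claim that
\begin{equation}\label{eq:return}
 \Q_t\big[\Pi_{j-1}e^{-|W_j-b_0|/2}\big]\ll\frac J{j-J}.
\end{equation}
This is trivial for $j=J+1$. Otherwise let $l=J+\lfloor(j-J)/2\rfloor$ and bound $\Pi_{j-1}$ by $\Pi_l$. Lemma~\ref{lem:walk} gives $\Q_t[\Pi_l]\ll J(j-J)^{-1/2}$ and $\Q_t[e^{-|W_j-b_0|/2}\mid\G_l]\ll(j-J)^{-1/2}$, which proves the claim. The layers $j\le n$ therefore contribute $O(N^{-9/4}J\log^3N)$ in total.

For $n<j\le n'$, \eqref{eq:theta-variance} gives
\[
 \Q_t[e^{-W_j}\mid\G_n]=e^{-W_n+n-j}\prod_{y_n<p\le y_j}(1+\E\theta_p^2)\ll e^{-W_n}e^{3(j-n)}.
\]
By \eqref{eq:return} with $j=n$, these layers contribute $O(K^3N^{-9/4}J)$. Altogether,
\[
 \E|X_{n'}-X_J|^2\ll N^{-9/4}J^2.
\]
The integral in (i) is $\E[X_{n'}\mid\F_u]$. By Doob's inequality, it stays within $N^{-1/2}J^{-1}$ of $X_J$ for all $y_n\le u\le Y_n$, outside an event of probability $O(N^{-5/4}J^4)$. The sum of these probabilities over $n$ is $O(N^{-1/5})$. Together with \eqref{eq:mean}, this proves (i).

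\emph{Proof of (ii).} Take $b=h$ and $q=N$, and work conditionally on $\G_J$, on the event $\mathcal A$. For $J<j\le n$ we have $e^{-j}\rho_j\Pi_j^h\le e^{-h}$, so the second bound in \eqref{eq:beta} gives
\[
 e^{-j}\int\beta^2\ll N^4e^{-h}\mu_j(0).
\]
Let $\Theta=\max_{J<j\le2N}\|\mu_j(0)\|_{L^N}$, which is finite. Since $X_n=\mu_n(\xi)$, Lemma~\ref{lem:layer} and the triangle inequality give
\[
 \big\|\mu_n(\xi)-\E[\mu_n(\xi)\mid\G_J]\big\|_{L^N}\ll N^4e^{-h/2}\Theta^{1/2}\qquad(J<n\le2N).
\]
As $\E[\mu_n(0)\mid\G_J]\le Z_{y_J}\le1$, the case $\xi=0$ shows that $\Theta\le2$. By Markov's inequality, $\mu_n(\xi)$ is then within $1/N$ of its conditional mean outside an event of probability at most $e^{-Nh/3}$. This allows a union bound over $n$ and $\xi$. Finally, \eqref{eq:mean} gives
\[
 \sqrt n\,\E[\mu_n(\xi)\mid\G_J]=\pi^{-1/2}\int e^{i\xi t}\rho_JW_J^+\,d\nu_N+O(J^{-7/30}),
\]
and the last integral is at most $e^{2J}/|\xi|$ in size by the variation bound in $\mathcal A$.
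\end{proof}

\begin{lemma}\label{lem:limit}
There is a finite random variable $V_\infty\ge0$ such that almost surely $D_N=V_\infty+O(J^{-1/5})$ for all large $N$. Moreover, $\sqrt{\log_2u}\,Z_u\to V_\infty$ in probability.
\end{lemma}

\begin{proof}
Fix one $n$ and one $u\in[y_n,y_{n+1}]$. On $\mathcal B$ we have $\Pi_n^{-4\log N}\ge1-N^{-8}$ throughout $[-N,N]$, so \eqref{eq:outside} shows that typically
\[
 0\le Z_u-\int\varrho_u\Pi_n^h\,d\nu_N\le N^{-3/4}+\int\varrho_u\big(\Pi_n^{-4\log N}-\Pi_n^h\big)\,d\nu_N.
\]
The last integral is nonnegative. By \eqref{eq:mean}, its conditional mean given $\G_J$ is $O(J^{-7/30}N^{-1/2})$ on $\mathcal A$. Markov's inequality and Proposition~\ref{prop:mass}(i) show that, for this $u$, typically
\begin{equation}\label{eq:one-scale}
 \sqrt n\,Z_u=D_N+O(J^{-1/5}).
\end{equation}
The choice $n=2N$, $u=y_{2N}$ is available in the macroblocks of both $N$ and $2N$. Hence typically $D_{2N}-D_N\ll J^{-1/5}$. Borel--Cantelli and summation over powers of $2$ give the first assertion, and \eqref{eq:one-scale} then gives the second.
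\end{proof}

\subsection{Peaks}
Estimate \eqref{eq:one-scale} concerns one scale at a time. We now locate the mass that could violate it at other scales. For each $n$, partition $[-N,N]$ into intervals $I$ of a common length between $e^{m-n}$ and $2e^{m-n}$, with midpoints $t_I$. Call $I$ a \emph{peak} if
\[
 W_j(t)\le b_0+\Delta\qquad\text{for some }t\in I\text{ and some }n-m<j\le n.
\]
Let $\mathcal P_n$ be the union of the peaks. It is determined by $\G_n$.

\begin{proposition}\label{prop:peaks}
Typically, for all $N\le n\le2N$ and $y_n\le u\le Y_n$,
\[
 \sum_{I\textnormal{ peak}}\frac1{1+|t_I|}\ll N^{0.83},\qquad\int_{\mathbb R\setminus\mathcal P_n}\varrho_u\,(1-g_n^2)\,d\nu\ll J^{-1/5}N^{-1/2}.
\]
\end{proposition}

\begin{proof}
If $I$ is a peak and $j$ is as in the definition, then $|I|\ge e^{-j}$, and so
\[
 e^jN^{-1.26}\le\sup_I\rho_j\le\frac1{|I|}\int_I\rho_j+\int_I|\rho_j'|\le e^j\int_I\rho_j\,(1+e^{-j}|W_j'|)\,dt.
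\]
Summing over $I$ and the $m$ possible values of $j$, and using \eqref{eq:weighted} and \eqref{eq:weighted-derivative}, bounds the first sum by $O(N^{1.26}mJ^3N^{-1/2})=O(N^{0.83})$.

Let $\tau=\tau(t)$ be the first $j>J$ with $W_j(t)\le b_0+\Delta$. For $t\notin\mathcal P_n$, \eqref{eq:sandwich} gives
\[
 1-g_n^2\le(1-\eta^2+N^{-8})+\eta^2(\Pi_n^{b_0}-\Pi_n^h)+\eta^2\1_{\{\tau\le n-m\}}.
\]
All three terms are nonnegative. The first two are acceptable by \eqref{eq:outside} and Proposition~\ref{prop:mass}(i).

For the third, let $E_t$ be the event that $\tau\le2N$ and that $W_j(t)\ge-3\log N$ for $\tau<j\le\max(N,\tau+m)$. This event does not depend on $n$. Its intersection with $\{\tau\le n-m\}$ belongs to $\G_n$, and agrees with $\{\tau\le n-m\}$ on $\mathcal B$ when $|t|\le N$. Hence on $\mathcal B$, for all $n$ and all $u\ge y_n$,
\begin{equation}\label{eq:dominate}
 \int\varrho_u\1_{\{\tau\le n-m\}}\,d\nu_N\le\int\varrho_u\,\Q_t(E_t\mid\F_u)\,d\nu_N.
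\end{equation}
The right side is a nonnegative martingale for $u\ge y_J$. If $\tau\le N/2$, then $E_t$ requires the walk to stay above $-3\log N$ for $N/2$ steps after time $\tau$. If $\tau>N/2$, it must stay above $b_0+\Delta$ until time $N/2$, and above $-3\log N$ for $m$ steps after time $\tau$. Lemma~\ref{lem:walk}(ii) therefore gives
\[
 \Q_t(E_t\mid\G_J)\ll\frac{\log N}{\sqrt N}+\frac{W_J^++\log N}{\sqrt N}\cdot\frac{\log N}{\sqrt m}.
\]
On $\mathcal A$, the martingale in \eqref{eq:dominate} thus starts from $O(J^{-1/3}N^{-1/2}\log N)$. By Doob's inequality, it typically never exceeds $J^{-1/5}N^{-1/2}$.
\end{proof}

\section{The prime martingale and removal of the peaks}\label{sec:removal}

In this section and the next, we write
\[
 y=y_n,\qquad L=K\log y,\qquad Y=Y_n=e^{7L},\qquad T=\exp(N^2).
\]
We study $x=e^s$ with $L\le s\le6L$. Let $\mathcal T_n$ be the set of multiples of $1/\lceil(6L)^{1/c_0}\rceil$ in $[L,6L]$. This set of test points contains the integers in $[L,6L]$ and has $e^{O(N)}$ elements.

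The function $\psi_z(v)=e^{-v/2}\sum_{k\le e^v,\,P(k)\le z}f(k)$ has Fourier transform $F_z(t)/(1/2+it)$. For a bounded, compactly supported function $g$, define
\[
 \psi_z^g(v)=\frac1{2\pi}\int g(t)\frac{F_z(t)}{1/2+it}e^{itv}\,dt,
\]
and write $\psi_z^T$ when $g=\1_{[-T,T]}$. We restore the primes in $(z,u]$ to a function $\phi$ by setting
\[
 \phi_{z,u}(v)=\phi(v)+\sum_{k\in\R_z,\ P(k)\le u}\frac{f(k)}{\sqrt k}\,\phi(v-\log k),\qquad\mathcal S\phi=\phi_{y,Y}-\phi.
\]
Fix a smooth function $\zeta$ with values in $[0,1]$, supported in $[-1/2,1/2]$ and equal to $1$ on $[-1/4,1/4]$. Our main term is $\mathcal S\varphi_n$, where
\[
 \varphi_n(v)=\zeta(v/L)\,\psi_y^{g_n}(v).
\]

\begin{proposition}\label{prop:reduction}
Typically, for all $N\le n\le2N$,
\begin{equation}\label{eq:localized}
 \|\psi_y^{g_n}-\varphi_n\|_2^2\le N^{-10}\log y
\end{equation}
and
\[
 \max_{s\in\mathcal T_n}\big|e^{-s/2}M_f(e^s)-\mathcal S\varphi_n(s)\big|\ll N^{1/4}K^{-1}.
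\]
\end{proposition}

\subsection{A stopped energy estimate}
Let $\phi$ be smooth and $\F_z$-measurable, with $\phi,\phi'\in L^2$. As $u$ increases from $z$ to $z'$, the process $\phi_{z,u}(s)$ is a martingale with increments $f(p)p^{-1/2}\phi_{z,p^-}(s-\log p)$. Apply Lemma~\ref{lem:sieve}(i) to the function $v\mapsto\max_u|\phi_{z,u}(s-v)|$. For any interval $I\supseteq[s-\log z',s]$, it bounds the sum of the squared moduli of these increments by a constant times
\[
 \U_{z,z'}(\phi;I)=\frac1{\log z}\int_I\Big(\max_{z\le u\le z'}|\phi_{z,u}|^2+z^{-1}\max_{z\le u\le z'}|\phi_{z,u}'|^2\Big).
\]
Lemma~\ref{lem:martingale}(i) then gives
\begin{equation}\label{eq:subgaussian}
 \Prob\big(|\phi_{z,z'}(s)-\phi(s)|>\lambda\sqrt v,\ \U_{z,z'}(\phi;I)\le v\bigm|\F_z\big)\le4e^{-c\lambda^2}.
\end{equation}
We abbreviate $\U(\phi)=\U_{y,Y}(\phi;\mathbb R)$.

\begin{lemma}\label{lem:energy}
Let $(g_\alpha)$ be a finite family of bounded $\F_y$-measurable functions supported in $[-T,T]$, and put $\mathcal Z_u=\int\varrho_u\sum_\alpha|g_\alpha|^2\,d\nu$. For every $a>0$,
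\[
 \Prob\Big(\sum_\alpha\U(\psi_y^{g_\alpha})>K^4a,\ \max_{y\le u\le Y}\mathcal Z_u\le a\Big)\le2e^{-cK}.
\]
\end{lemma}

\begin{proof}
The Fourier transform of $\phi_{\alpha,u}=(\psi_y^{g_\alpha})_{y,u}$ is
\[
 g_\alpha(t)\frac{F_y(t)}{1/2+it}\prod_{y<p\le u}\big(1+f(p)p^{-1/2-it}\big).
\]
This equals $g_\alpha F_u/(1/2+it)$ in the Rademacher model. In the Steinhaus model there is an extra factor $\prod_{y<p\le u}(1-f(p)^2p^{-1-2it})$, which is $O(K)$ for $u\le Y$. Since $C_f(u)\ll K\log y$ and $T^2\le y$, Plancherel gives
\begin{equation}\label{eq:plancherel}
 \frac1{\log y}\sum_\alpha\big(\|\phi_{\alpha,u}\|_2^2+y^{-1}\|\phi_{\alpha,u}'\|_2^2\big)\ll K^3\mathcal Z_u.
\end{equation}

Condition on $\F_y$; we may assume that $\mathcal Z_y\le a$. Let $\sigma$ be the first prime in $(y,Y]$ with $\mathcal Z_\sigma>a$, and put $\sigma=Y$ if there is none. Then $\mathcal Z_\sigma\le2a$ by \eqref{eq:local}. Consider the adapted increasing process
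\[
 A_u=\sum_\alpha\U_{y,\min(u,\sigma)}(\psi_y^{g_\alpha};\mathbb R),
\]
indexed by $y$ and the primes in $(y,Y]$, and taken to be zero before time $y$. The difference $A_Y-A_{u^-}$ is at most the expression defining $A_Y$ with the maxima of the stopped martingales restricted to times at least $u$. The conditional $L^2$ inequality of Doob, applied at each point of $\mathbb R$, and \eqref{eq:plancherel} at time $\sigma$ give $\E[A_Y-A_{u^-}\mid\F_u]\ll K^3a$. By Lemma~\ref{lem:martingale}(ii), $A_Y>K^4a$ with probability at most $2e^{-cK}$. On the event in the statement, $\sigma=Y$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduction}}
We use the typical events of Section~\ref{sec:chaos}, which already cover all $n$. Every further exceptional event below has probability $O(N^{-2})$ for each $n$, so a union bound over $n$ is harmless.

\emph{Step 1: truncating the frequencies.} The truncated Perron formula reads
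\[
 \frac1{2\pi}\int_{-T}^T\frac{e^{itv}}{1/2+it}\,dt=e^{-v/2}\1_{\{v\ge0\}}+O\big(\min\{1,(T|v|)^{-1}\}\big).
\]
Let $y^{1/N^2}\le z\le z'\le Y$ and $v\ge L/2$. By orthogonality,
\begin{equation}\label{eq:perron}
 \E\big|\psi_{z'}(v)-(\psi_z^T)_{z,z'}(v)\big|^2\ll\frac1z+\sum_{P(k)\le Y}\frac1k\min\Big\{1,\frac1{T^2|v-\log k|^2}\Big\}\ll T^{-1/2}.
\end{equation}
Here $1/z$ accounts for the integers divisible by the square of a prime above $z$, and the sum is estimated by splitting at $|v-\log k|=T^{-1/2}$. For any given pair $(z,z')$, Markov's inequality therefore lets us assume that this difference is at most $1$ at every test point. The pairs $(y,Y)$ and $(y,y)$ give
\begin{equation}\label{eq:first-split}
 e^{-s/2}M_f(e^s)=\psi_y(s)+\mathcal S\psi_y^T(s)+O(1)\qquad(s\in\mathcal T_n).
\end{equation}

\emph{Step 2: the smooth integers.} Let $z=y^{1/N^2}$ and $\phi=\psi_z^T$. By \eqref{eq:smooth}, $\E|\psi_z(s)|^2\ll e^{-N^2}$ for $s\ge L$. Using also the pairs $(z,z)$ and $(z,y)$ in Step 1, we may assume that $\psi_y(s)=\phi_{z,y}(s)-\phi(s)+O(1)$ on $\mathcal T_n$. Doob's inequality, \eqref{eq:perron} and \eqref{eq:smooth} give
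\[
 \E\,\U_{z,y}(\phi;[L/2,6L])\ll\frac L{\log z}\big(e^{-K/4}+T^{-1/2}\big)+\frac{T^2\log y}z\ll N^{-10}.
\]
By Markov's inequality and \eqref{eq:subgaussian} with $v=N^{-2}$ and $\lambda=N$, we conclude that $\psi_y(s)=O(1)$ on $\mathcal T_n$.

It remains to treat $\mathcal S\psi_y^T$ in \eqref{eq:first-split}. Put $g_*=(1-g_n)\1_{[-T,T]\setminus\mathcal P_n}$, and put $g_I=(1-g_n)\1_I$ for each peak $I$. Then
\begin{equation}\label{eq:second-split}
 \psi_y^T=\varphi_n+(\psi_y^{g_n}-\varphi_n)+\psi_y^{g_*}+\sum_{I\text{ peak}}\psi_y^{g_I}.
\end{equation}

\emph{Step 3: localization.} Let $\phi=\psi_y^{g_n}-\varphi_n$. We have $g_nF_y=\eta e^{\Lambda}$, where
\[
 \Lambda=\log F_y+\frac12\sum_{J<j\le n}\log\chi(W_j-h),\qquad|e^\Lambda|\le|F_y|.
\]
Every derivative of $\log\chi$ of positive order is bounded. The chain rule, H\"older's inequality and Lemma~\ref{lem:walk}(i) show that, for $r\ge1$, the $L^q(\Q_t)$ norm of $\Lambda^{(r)}(t)$ is $\ll_{r,q}\sum_{j\le n}e^{jr}\ll e^{nr}$. Since $\phi$ vanishes on $[-L/4,L/4]$ and $|\phi|\le|\psi_y^{g_n}|$, Plancherel and \eqref{eq:tilt} give
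\[
 \E\|\phi\|_2^2\ll_rL^{-2r}\,\E\int\Big|\partial_t^r\frac{\eta e^\Lambda}{1/2+it}\Big|^2dt\ll_rL^{-2r}e^{2nr}C_f(y)\ll K^{-2r}\log y.
\]
With $r=10^5$ this is $O(N^{-20}\log y)$, which proves \eqref{eq:localized}. Also $\E\|\phi'\|_2^2\ll N^2\log y$. By orthogonality, passing from $\phi$ to $\phi_{y,Y}$ multiplies these two means by $\prod_{y<p\le Y}(1+1/p)\ll K$. Doob's inequality gives $\E\,\U(\phi)\ll N^{-10}$, and as in Step 2 we get $\mathcal S\phi=O(1)$ on $\mathcal T_n$.

\emph{Step 4: the part of small mass.} We have $(1-g_n)^2\le1-g_n^2$. By Proposition~\ref{prop:peaks} and Lemma~\ref{lem:energy}, we may assume that $\U(\psi_y^{g_*})\ll K^4J^{-1/5}N^{-1/2}$. Apply \eqref{eq:subgaussian} with $\lambda=C\sqrt N$, where $C$ is large enough for a union bound over $\mathcal T_n$. This gives
\[
 \max_{s\in\mathcal T_n}|\mathcal S\psi_y^{g_*}(s)|\ll N^{1/4}K^2J^{-1/10}\ll N^{1/4}K^{-1}.
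\]

\emph{Step 5: the peaks.} Write $\U_I=\U(\psi_y^{g_I})$. Apply Lemma~\ref{lem:energy} to the family $(1+|t_I|)^{1/2}g_I$. In view of \eqref{eq:weighted}, we may assume that
\begin{equation}\label{eq:peak-energy}
 \sum_{I\text{ peak}}(1+|t_I|)\,\U_I\ll K^4J^2N^{-1/2}.
\end{equation}
In particular $\U_I\le1$, so $\|\mathcal S\psi_y^{g_I}\|_2^2\le4e^n$. The Fourier transform of $\mathcal S\psi_y^{g_I}$ is supported in $I$. By Cauchy--Schwarz,
\[
 \Big|\frac d{ds}\big(e^{-it_Is}\mathcal S\psi_y^{g_I}(s)\big)\Big|\ll|I|^{3/2}e^{n/2}\ll e^{3m/2-n}.
\]
Up to an error $O(e^{-m})$, it therefore suffices to bound $|\mathcal S\psi_y^{g_I}|$ on a fixed net of spacing $e^{n-3m}$ in $[L,6L]$. This net has at most $e^{4m}$ points, far fewer than $\mathcal T_n$.

Condition on $\F_y$, which determines the peaks. There are at most $N^2$ of them by Proposition~\ref{prop:peaks}. Apply \eqref{eq:subgaussian} with $\lambda=C\sqrt m$ to every peak, every point of the net, and every $v=2^{-l}$ with $0\le l\le N$. Outside an event of probability $O(e^{-m})$, every peak satisfies
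\[
 \sup_{L\le s\le6L}|\mathcal S\psi_y^{g_I}(s)|\ll\sqrt{m\,\U_I}+e^{-m}.
\]
By Cauchy--Schwarz, Proposition~\ref{prop:peaks} and \eqref{eq:peak-energy}, the sum over the peaks is
\[
 \ll\big(m\cdot N^{0.83}\cdot K^4J^2N^{-1/2}\big)^{1/2}+1\ll N^{1/5}.
\]
Inserting Steps 2--5 into \eqref{eq:first-split} and \eqref{eq:second-split} proves the proposition.\qed

\section{A Gaussian comparison for the main term}\label{sec:gaussian}

Put $\vartheta=1/2$ in the Steinhaus model and $\vartheta=1$ in the Rademacher model. Then
\begin{equation}\label{eq:vartheta}
 \E\big[\Re(f(p)A)\Re(f(p)B)\big]=\vartheta\Re(A\overline B)\qquad(A,B\in\K).
\end{equation}

\begin{lemma}\label{lem:stein}
Let $q\ge3$ and $d\ge1$, and let $\alpha$ range over at most $e^q$ indices. Let $c_\alpha:\mathbb N\to\K$ be finitely supported on $\{k\in\R_y:\omega(k)\le d\}$. Suppose that
\[
 \|c_\alpha\|_2\le1,\qquad\sum_k|c_\alpha(pk)|^2\le R/p\quad\text{for all }p,
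\]
and that each matrix $(c_\alpha(ab))_{a,b\in\R_y}$ has operator norm at most $\varepsilon$. Let $S_\alpha=\Re\sum_kc_\alpha(k)f(k)$, and let $(G_\alpha)$ be a centred Gaussian vector with the same covariance. Then for every interval $I$,
\[
 \Prob\big(\operatorname{dist}(\max_\alpha S_\alpha,I)>3\big)\le\Prob\big(\max_\alpha G_\alpha\notin I\big)+q^{Cd}\big(\varepsilon+R^{3/2}y^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
The function $\Phi(x)=q^{-1}\log\sum_\alpha e^{qx_\alpha}$ is within $1$ of $\max_\alpha x_\alpha$. Let $U=u\circ\Phi$, where $u$ is smooth with values in $[0,1]$, vanishes within distance $1$ of $I$, equals $1$ at distance at least $2$ from $I$, and has its first three derivatives bounded by an absolute constant. Direct differentiation gives
\[
 \sum_{\alpha,\beta}|\partial_{\alpha\beta}U|\ll q,\qquad\sum_{\alpha,\beta,\gamma}|\partial_{\alpha\beta\gamma}U|\ll q^2
\]
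at every point. It suffices to bound $|\E U(S)-\E U(G)|$.

Define
\[
 A_{p,\alpha}=\sum_k\frac{c_\alpha(pk)}{\omega(pk)}f(k),\qquad B_{p,\alpha}=\sum_kc_\alpha(pk)f(k),\qquad\Gamma_{\alpha\beta}=\vartheta\Re\sum_pA_{p,\alpha}\overline{B_{p,\beta}},
\]
and $\delta_p=\max_\alpha(|A_{p,\alpha}|+|B_{p,\alpha}|)$. Then $S_\alpha=\sum_p\Re(f(p)A_{p,\alpha})$. None of $A_{p,\alpha}$, $B_{p,\alpha}$ and $S_\alpha-\Re(f(p)B_{p,\alpha})$ involves $f(p)$.

Take $G$ independent of $f$, and let $X=\sqrt\tau S+\sqrt{1-\tau}\,G$ for $0<\tau<1$. In the expression $\sum_\alpha\E[\partial_\alpha U(X)\Re(f(p)A_{p,\alpha})]$, expand $\partial_\alpha U$ to first order about the point $X^{(p)}$ obtained by setting $f(p)=0$, and average over $f(p)$. The constant term vanishes, and the linear term is evaluated by \eqref{eq:vartheta}. The Taylor remainder is $O(\tau q^2\delta_p^3)$, and so is the cost of replacing $X^{(p)}$ by $X$ afterwards. Summing over $p$ gives
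\[
 \sum_\alpha\E[\partial_\alpha U(X)S_\alpha]=\sqrt\tau\sum_{\alpha,\beta}\E[\partial_{\alpha\beta}U(X)\Gamma_{\alpha\beta}]+O\Big(\tau q^2\sum_p\E\delta_p^3\Big).
\]
Let $\Sigma_{\alpha\beta}=\vartheta\Re\sum_kc_\alpha(k)\overline{c_\beta(k)}$ be the common covariance. Gaussian integration by parts gives $\sum_\alpha\E[\partial_\alpha U(X)G_\alpha]=\sqrt{1-\tau}\sum_{\alpha,\beta}\Sigma_{\alpha\beta}\E\,\partial_{\alpha\beta}U(X)$. Differentiating $\E U(X)$ in $\tau$, we obtain
\begin{equation}\label{eq:interpolate}
 |\E U(S)-\E U(G)|\ll q\,\E\max_{\alpha,\beta}|\Gamma_{\alpha\beta}-\Sigma_{\alpha\beta}|+q^2\sum_{p>y}\E\delta_p^3.
\end{equation}

The $L^q$ norm of a maximum of $e^{2q}$ variables is at most $e^2$ times the largest of their $L^q$ norms. Lemma~\ref{lem:moments}(ii) thus gives $\|\delta_p\|_{L^q}\ll(2q)^{d/2}(R/p)^{1/2}$, which handles the last sum in \eqref{eq:interpolate}. Extracting the greatest common divisor $r$ of the two arguments in $\Gamma_{\alpha\beta}$, we find
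\[
 \Gamma_{\alpha\beta}=\vartheta\Re\sum_{(a,b)=1}\lambda(a,b)f(a)\overline{f(b)},\qquad\lambda(a,b)=\sum_{r\in\R_y}\frac{\omega(r)}{\omega(r)+\omega(a)}c_\alpha(ra)\overline{c_\beta(rb)},
\]
where $a,b\in\R_y\cup\{1\}$. The term $a=b=1$ is $\Sigma_{\alpha\beta}$. For each fixed $a$, the operator norm bound gives
\[
 \sum_{b>1}|\lambda(a,b)|^2\le\varepsilon^2\sum_r|c_\alpha(ra)|^2,
\]
and the sum of the right side over $a$ is at most $2^d\varepsilon^2$. When $b=1$ and $\omega(a)$ has a fixed value in $[1,d]$, the weight depends only on $r$, and the same bound gives $\sum_a|\lambda(a,1)|^2\le\varepsilon^2$. Lemma~\ref{lem:moments}(ii) now yields
\[
 \|\Gamma_{\alpha\beta}-\Sigma_{\alpha\beta}\|_{L^q}\le(2q)^d(2^d+d)^{1/2}\varepsilon.
\]
Inserting this into \eqref{eq:interpolate} completes the proof.
\end{proof}

Let $\mathcal C_n\in\G_n$ be the event on which $\mathcal A$ occurs and, for this value of $n$, we have \eqref{eq:localized}, Proposition~\ref{prop:mass}(ii), and the case $b=h$, $u=y_n$ of Proposition~\ref{prop:mass}(i). Typically all the $\mathcal C_n$ occur. Put
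\[
 \varepsilon_N=\Big(\frac{1+D_N}K\Big)^{1/2}.
\]

\begin{proposition}\label{prop:maximum}
Fix $w\in\K$ with $|w|=1$, and a nonempty deterministic set $\mathcal V\subseteq[L,6L]$ of multiples of $\lceil e^{3J}\rceil$. On $\mathcal C_n$, with conditional probability $1-O(N^{-10})$ given $\G_n$,
\begin{align*}
 n^{-1/4}\max_{s\in\mathcal T_n}\Re\big(\overline w\,\mathcal S\varphi_n(s)\big)&\le\sqrt{\kappa D_N}+O(\varepsilon_N),\\
 n^{-1/4}\max_{s\in\mathcal V}\Re\big(\overline w\,\mathcal S\varphi_n(s)\big)&=\sqrt{\kappa D_N}\,\Big(\frac{\log|\mathcal V|}n\Big)^{1/2}+O(\varepsilon_N).
\end{align*}
\end{proposition}

\begin{proof}
Condition on $\G_n$. For $L\le s\le6L$, put $c_s(k)=\overline wk^{-1/2}\varphi_n(s-\log k)$ if $k\in\R_y$, and $c_s(k)=0$ otherwise. This vanishes unless $L/2\le\log k\le7L$, in which case $\omega(k)\le7K$. Thus $\overline w\,\mathcal S\varphi_n(s)=\sum_kc_s(k)f(k)$. In the Rademacher model, $g_n$ is even and $F_y(-t)=\overline{F_y(t)}$, so $c_s$ is real.

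\emph{The covariance.} On $\mathcal C_n$ we have $\mu_n(0)\ll J^2N^{-1/2}$. By Plancherel,
\[
 \int\psi_y^{g_n}(v+\xi)\overline{\psi_y^{g_n}(v)}\,dv=C_f(y)\mu_n(\xi),\qquad\|\varphi_n^{(r)}\|_2^2\ll N^{2r}\mu_n(0)\log y\quad(r=0,1,2).
\]
The product $C_f(y)\prod_{p\le y}(1-1/p)$ is $1$ in the Steinhaus model and $6/\pi^2+O(1/y)$ in the Rademacher model. In both cases it is $\kappa/(2\vartheta)+O(1/y)$. Lemma~\ref{lem:sieve}(ii) and \eqref{eq:localized} therefore give
\[
 \Sigma_{ss'}=\vartheta\Re\sum_kc_s(k)\overline{c_{s'}(k)}=\frac\kappa2\Re\mu_n(s-s')+O\Big(\frac{\mu_n(0)}K+N^{-2}\Big).
\]
By the definition of $\mathcal C_n$, it follows that
\begin{equation}\label{eq:covariance}
 \sqrt n\,\Sigma_{ss}=\tfrac12\kappa D_N+O(\varepsilon_N^2),\qquad\sqrt n\,\Sigma_{ss'}=O(\varepsilon_N^2)\quad(s\ne s'\text{ in }\mathcal V).
\end{equation}
In particular $\|c_s\|_2\le1$. Lemma~\ref{lem:sieve}(i), applied to $\varphi_n'$, also gives
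\begin{equation}\label{eq:lipschitz}
 \|c_s-c_{s'}\|_2\ll N|s-s'|.
\end{equation}

\emph{The operator norm.} Since $\rho_n\Pi_n^h\le e^{n-h}$, the Fourier transform of $\psi_y^{g_n}$ is $O(e^{n-h/2})$. It is supported in $[-N,N]$, so $\sup|\varphi_n|\le e^{O(N)}$, and we may take $R=e^{O(N)}$ in Lemma~\ref{lem:stein}. We have
\[
 \varphi_n(v)=\frac1{2\pi}\int\widehat\zeta(\xi)\,e^{i\xi v/L}\psi_y^{g_n}(v)\,d\xi.
\]
A modulation multiplies the matrix in Lemma~\ref{lem:sieve}(iii) on both sides by unitary diagonal matrices. Hence the matrix $((ab)^{-1/2}\varphi_n(s-\log ab))_{a,b\in\R_y}$ has norm $O(e^{-h/2})$. Up to the factor $\overline w$, the matrix $(c_s(ab))$ is obtained from it by deleting the entries with $(a,b)>1$. The squared moduli of those entries sum to at most $e^{O(N)}\sum_{p>y}p^{-2}$.

Thus Lemma~\ref{lem:stein} applies to any set of test points, with $q=N^2$, $d=7K$ and $\varepsilon\ll e^{-h/2}$. Since $h=K^{10}$, its error term is $O(N^{-10})$.

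\emph{The Gaussian maxima.} It remains to prove the two estimates for the Gaussian vector $(G_s)$. By \eqref{eq:gauss-upper}, each maximum is within $\log N$ of its mean with probability $1-O(N^{-10})$, and $\log N\ll n^{1/4}\varepsilon_N$. For the set $\mathcal V$, \eqref{eq:covariance} allows us to take
\[
 \sigma_\pm=n^{-1/4}\big(\sqrt{\kappa D_N/2}+O(\varepsilon_N)\big)
\]
in \eqref{eq:gauss-upper} and \eqref{eq:gauss-lower}. Since $\log|\mathcal V|\ll n$, this gives the second estimate. For the first, choose a subset of $\mathcal T_n$ with $O(LN^2)$ elements that comes within $N^{-2}$ of every test point. By \eqref{eq:lipschitz} and \eqref{eq:gauss-upper}, passing to this subset changes the expected maximum by $O(N^{-1}\sqrt{\log|\mathcal T_n|})=O(1)$. On the subset, the expected maximum is at most $\sigma_+\sqrt{2n+O(\log N)}$, as required.
\end{proof}

\section{Proof of the main theorems}

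Let $\mathcal W$ be the set of $N$-th roots of unity in the Steinhaus model, and let $\mathcal W=\{\pm1\}$ in the Rademacher model. For $z\in\K$,
\begin{equation}\label{eq:directions}
 |z|\le\big(1+O(N^{-2})\big)\max_{w\in\mathcal W}\Re(\overline wz).
\end{equation}
For each $n$, divide $[L,6L]$ into ten intervals $I_1,\dots,I_{10}$ of length $L/2$. For $1\le r\le10$ and each integer $0\le l\le n-3J$, fix a set $\mathcal V_{r,l}\subseteq I_r$ consisting of $\lceil e^l\rceil$ multiples of $\lceil e^{3J}\rceil$. This is possible because $L=Ke^n$.

There are $O(N^3)$ choices of $(n,r,l,w)$. Hence typically the conclusions of Proposition~\ref{prop:maximum} hold for all of them at once. Write
\[
 \mathfrak m(s)=n^{-1/4}e^{-s/2}M_f(e^s),\qquad R_\infty=\sqrt{\kappa V_\infty},\qquad\delta_N=(1+R_\infty)K^{-1/2},
\]
with $V_\infty$ as in Lemma~\ref{lem:limit}. By that lemma, Proposition~\ref{prop:reduction} and Borel--Cantelli, the following hold almost surely for all large $N$ and all $(n,r,l,w)$:
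\begin{align}
 \max_{s\in\mathcal T_n}\Re(\overline w\,\mathfrak m(s))&\le R_\infty+O(\delta_N),\label{eq:final-upper}\\
 \max_{s\in\mathcal V_{r,l}}\Re(\overline w\,\mathfrak m(s))&=R_\infty\sqrt{l/n}+O(\delta_N).\label{eq:final-lower}
\end{align}
By \eqref{eq:directions} and Lemma~\ref{lem:interpolation}, the bound \eqref{eq:final-upper} implies
\begin{equation}\label{eq:all-points}
 \sup_{L\le s\le6L}|\mathfrak m(s)|\le R_\infty+O(\delta_N).
\end{equation}

Let $X$ be large. Doubling $N$ multiplies $K$ by less than $e$, so we can choose $N$ and $n$ with $L\le\log X\le eL$. The interval $[\log X,2\log X]$ then lies in $[L,6L]$ and contains some $I_r$. For $X\le x\le X^2$ we have $\log_2x=n+O(\log N)$. Combining \eqref{eq:all-points} with the case $l=n-3J$ of \eqref{eq:final-lower} gives
\[
 \max_{X\le x\le X^2}\frac{|M_f(x)|}{\sqrt x(\log_2x)^{1/4}}=R_\infty+O(\delta_N).
\]
Since $K^{1/2}=N^{1/20000}$, the error is eventually at most $(\log_2X)^{-c}$ with $c=10^{-5}$.

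On the event $V_\infty=0$, this formula would give $M_f(x)\ll\sqrt x(\log_2x)^{1/4-c}$. By Harper's lower bound \eqref{eq:harper-lower} with $V(x)=\log_3x$, that event has probability zero. Together with Lemma~\ref{lem:limit}, this proves Theorem~\ref{thm:main}.

Finally, fix $l$ and $w$, and let $s\in\mathcal V_{r,l}$ attain the maximum in \eqref{eq:final-lower}. Applying \eqref{eq:final-lower} in all directions and using \eqref{eq:directions}, we get
\[
 |\mathfrak m(s)|\le R_\infty\sqrt{l/n}+o(1),\qquad\Re(\overline w\,\mathfrak m(s))\ge R_\infty\sqrt{l/n}-o(1).
\]
Hence $\mathfrak m(s)=wR_\infty\sqrt{l/n}+o(1)$, uniformly in $l$ and $w$. As $N\to\infty$, the points $wR_\infty\sqrt{l/n}$ become dense in $\{z\in\K:|z|\le R_\infty\}$. Together with \eqref{eq:all-points}, this proves Theorem~\ref{thm:cluster}.\qed

\end{document}
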